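\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent\textsc{Proof:} }{\hfill$\Box$\medskip}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dvol}{d\mathrm{vol}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Exponential Growth \\ in Superradiant Instabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We use the symplectic structure of covariant phase space to deduce exponential
growth from negative canonical energy. The main result is that Friedman's
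ergoregion instability is exponential: on every stationary, axisymmetric,
asymptotically flat space-time with an ergoregion and no horizon, whose Killing
fields span a timelike direction at each point, the wave equation has growing
modes for all large azimuthal numbers, and their number obeys a Weyl law. We also
find growing Klein-Gordon modes for every mass above the Breitenlohner-Freedman
bound on every non-extremal Kerr-AdS black hole violating the Hawking-Reall bound,
and for every positive mass on every rotating subextremal Kerr black hole.
\end{abstract}

\section{Introduction}

An awkward feature of the theory of waves on rotating backgrounds is that its best
known instabilities are less firmly established than their reputation suggests.
Where the stationary Killing field becomes spacelike, a wave can carry negative
energy, and if such a wave is confined but leaks positive energy, its amplitude
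ought to grow exponentially. There are three classical instances: a star with an
ergoregion \cite{Fr,CS}, a massive field around a Kerr black hole \cite{ZE,De},
and a rapidly rotating black hole in anti-de Sitter space \cite{HR}. In each of
them, exponential growth is expected whenever the mechanism is present. To the best
of our knowledge, this has not been proved in any of them.

The existing theorems come from two methods, whose strengths are complementary.
\begin{itemize}
\item Mode analysis gives exponential growth, but so far only for special values
of the parameters, since it proceeds by perturbing a mode of real frequency. On a
given rotating Kerr space-time, Shlapentokh-Rothman \cite{SR} obtains growing modes
for an open family of masses. Dold \cite{Do} does the same on a given Kerr-AdS
space-time violating the Hawking-Reall bound, and for a given mass he finds some
unstable Kerr-AdS space-time. Moschidis \cite{Mo1} obtains growing modes for
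specially designed potentials and metrics.
\item The canonical energy method \cite{Fr,HW,GHIW} is general, but gives no
exponential rate. Its strongest rigorous outcome for ergoregions is the theorem of
Moschidis \cite{Mo2} that, under a unique continuation condition, some solutions
have unbounded energy. Prabhu and Wald \cite{PW} do obtain exponential growth, but
for static backgrounds or axisymmetric perturbations, where there is no
superradiance.
\end{itemize}

The present paper combines the generality of the second method with the conclusion
of the first. It uses the language of covariant phase space, as described by
Forger and Romero \cite{FR}: the symplectic form is the flux of a conserved
current, and its inverse is the causal Green function, which defines the Peierls
bracket. In Sect.~2, we regard the canonical energy derived from this form as an
indefinite scalar product and show that its negative directions count growing
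modes, up to a defect at frequency zero. In Sect.~3, we bound this defect and use
the Green function to pass from modes to compactly supported data, which settles
the case of axisymmetric ergoregions (Theorem~\ref{T2}). We then treat Kerr-AdS
(Theorem~\ref{T3}) and, by a separate argument based on the sign of the symplectic
flux, Kerr (Theorem~\ref{T4}). Sect.~4 comments on what is new and what remains
open. The classical results that we use are stated in the Appendix.

\section{Canonical Energy}

\subsection{Overview}

Let $\cM=\mathbb R\times\Sigma$, with $\Sigma$ connected of dimension $d\ge2$,
carry a smooth metric
\[
 g=-N^2dt^2+h_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)
\]
whose coefficients do not depend on $t$. We suppose that the circle
$\mathbb R/2\pi\mathbb Z$ acts on $\Sigma$ preserving $N$, $\beta$ and $h$, and
call its generator $\Phi$. The \emph{ergoregion} is the set $\{|\beta|_h>N\}$ on
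which $T=\partial_t$ is spacelike. Put $D=\beta^i\partial_i$ and
\[
 \langle u',u\rangle=\int_\Sigma\bar u'u\,N^{-1}\dvol_h,\qquad
 q(u',u)=\int_\Sigma(\nabla\bar u'\cdot\nabla u+\mu^2\bar u'u)\,N\,\dvol_h
         -\langle Du',Du\rangle .
\]
The Klein-Gordon equation $(\Box_g-\mu^2)\psi=0$ then reads
\begin{equation}\label{KG}
 \ddot\psi+2iB\dot\psi+A\psi=0,
\end{equation}
where $B=\frac i2(D-D^*)$ and $A$ is the differential operator associated with $q$.
Both are formally self-adjoint. A \emph{mode} of frequency $\omega$ and azimuthal
number $m$ is a nonzero solution $e^{-i\omega t}u$ with $\Phi u=imu$, so that
\begin{equation}\label{pencil}
 (A+2\omega B-\omega^2)\,u=0 .
\end{equation}
It is \emph{growing} if $\Im\omega>0$.

\subsection{Covariant Phase Space}

For two solutions $\phi$ and $\psi$, the symplectic current
$\psi\,d\bar\phi-\bar\phi\,d\psi$ is conserved. If one of them has spatially compact
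support, its flux through a surface of constant $t$ is the symplectic form
\cite{CW,FR},
\[
 \Omega(\phi,\psi)=\langle\dot\phi,\psi\rangle-\langle\phi,\dot\psi\rangle
                   -2i\langle\phi,B\psi\rangle .
\]
By eq.~(\ref{KG}), the \emph{canonical energy} $E(\phi,\psi)=\Omega(\phi,\dot\psi)$
is the conserved Hermitian form
\[
 E(\phi,\psi)=\langle\dot\phi,\dot\psi\rangle+q(\phi,\psi).
\]
Suppose that the surfaces of constant $t$ are Cauchy surfaces, and let $G$ be the
retarded minus the advanced Green operator of $\mu^2-\Box_g$. The central identity
of \cite{FR} states that $Gf$ is the Hamiltonian vector field of the observable
defined by the test function $f$, that is,
$\Omega(Gf,\psi)=\int_\cM\bar f\psi\,\dvol_g$ for every smooth solution $\psi$.
(To check it, integrate the divergence of the current, with the retarded solution
in place of $Gf$, up to a surface to the future of the support of $f$.) Therefore,
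\begin{equation}\label{peierls}
 E(Gf,\psi)=\int_\cM\bar f\,\dot\psi\;\dvol_g .
\end{equation}
In particular, the negative directions of the energy are the negative directions
of $\partial_tG$, the time derivative of the Peierls bracket.

\subsection{The Index Theorem}

Fix $m$ and consider the smooth compactly supported functions with $\Phi u=imu$.
Let $\cH$ be their completion in the norm $\|\cdot\|$ of $\langle\cdot,\cdot\rangle$.
Let $\cE\subset H^1_{\rm loc}(\Sigma)$ be their completion in a Hilbert norm
$\|\cdot\|_1$, to be specified in each application, and let $\cF\subset\cE\cap\cH$
be their completion in $\|\cdot\|+\|\cdot\|_1$. We make two hypotheses.
\begin{itemize}
\item[(H1)] The form $q$ is bounded on $\cE$, and $B:\cE\to\cH$ is bounded. There
are $c>0$ and a bounded function $\chi$ such that $u\mapsto\chi u$ is compact from
$\cE$ to $\cH$ and $q(u,u)+\|\chi u\|^2\ge c\|u\|_1^2$.
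\item[(H2)] For real $\omega\ne0$, eq.~(\ref{pencil}) has no nonzero solution
in $\cF$.
\end{itemize}
On the space $\cK=\cE\oplus\cH$ of pairs $v=(u,w)=(\psi,i\dot\psi)$, the energy is
$E(v',v)=q(u',u)+\langle w',w\rangle$, and eq.~(\ref{KG}) becomes $i\dot v=Lv$, with
\[
 L(u,w)=(w,\,Au+2Bw),\qquad \dom L=\{(u,w):Au\in\cH,\ w\in\cF\}.
\]
The eigenvectors of $L$ with eigenvalue $\omega\neq0$ are the pairs $(u,\omega u)$
in which $u\in\cF$ solves eq.~(\ref{pencil}). We write $\nu(m)$ for the \emph{number
of growing modes}, meaning the total algebraic multiplicity of the eigenvalues with
$\Im\omega>0$. We write $\kappa(m)$ for the \emph{Morse index}, the largest dimension
of a subspace of $\cE$ on which $q$ is negative definite.

\begin{theorem}\label{T1}
Under (H1) and (H2), $\kappa(m)$ is finite and
\[
 \kappa(m)-\dim\cN_0\;\le\;\nu(m)\;\le\;\kappa(m),
\]
where $\cN_0\subset\dom L$ is a finite-dimensional invariant subspace on which $L$
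is nilpotent and $E\le0$. If $\Omega(u,u)=-2i\langle u,Bu\rangle$ is nonzero for
every nonzero stationary solution $u\in\cF$, then $\nu(m)=\kappa(m)$. The nonreal
eigenvalues of $L$ occur in complex conjugate pairs.
\end{theorem}

\begin{proof}
By (H1), $q$ is a compact perturbation of a scalar product defining the topology of
$\cE$. Hence $\kappa=\kappa(m)$ is finite, the radical of $E$ is the
finite-dimensional space $\cR=\{(u,0):Au=0\}=\ker L$, and $\cK/\cR$ is a Pontryagin
space with $\kappa$ negative squares. The operator $L$ is $E$-symmetric, because
\[
 E(v',Lv)=q(u',w)+q(w',u)+2\langle w',Bw\rangle\qquad(v',v\in\dom L).
\]
For real $y\neq0$, the equation $(L-iy)(u,w)=(f_1,f_2)$ is equivalent to
$u=(w-f_1)/iy$ together with
\[
 q(w',w)+2iy\langle w',Bw\rangle+y^2\langle w',w\rangle
 =q(w',f_1)+iy\langle w',f_2\rangle\qquad\mbox{for all }w'\in\cF .
\]
If $|y|>\sup|\chi|$, the left side is coercive on $\cF$, so $L-iy$ has a bounded
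inverse by the Lax-Milgram lemma. This inverse preserves $\cR$, and it follows that
$L$ induces a self-adjoint operator on $\cK/\cR$. Its nonreal eigenvalues are those
of $L$, so the last assertion follows from Pontryagin's theorem (a).

The same theorem, after taking the preimage in $\cK$, gives an invariant subspace
$\cN\subset\dom L$ of dimension $\kappa+\dim\cR$, containing $\cR$, on which $E\le0$
and all eigenvalues have $\Im\omega\ge0$. By (H2), the only real one can be zero.
If $\cN_0$ denotes its root space in $\cN$, we get
\[
 \nu(m)\ge\kappa+\dim\cR-\dim\cN_0 .
\]
On the other hand, root vectors of $L$ with eigenvalues $\omega,\omega'$ are
$E$-orthogonal unless $\omega'=\bar\omega$. So those with $\Im\omega>0$ span a
subspace on which $E$ vanishes and which meets $\cR$ trivially. Its dimension is
therefore at most $\kappa$.

Finally, suppose that $\cN_0\neq\cR$. Then $L(u,w)=(u_0,0)$ for some $(u,w)$ and some
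$u_0\ne0$ with $Au_0=0$. Thus $u_0=w\in\cF$ and $Au=-2Bu_0$, which implies
$2\langle u_0,Bu_0\rangle=-q(u_0,u)=0$.
\end{proof}

\section{Superradiant Instabilities}

\subsection{Ergoregions without Horizons}

In this subsection and the next, $\mu=0$, $\Sigma$ has no boundary, and we assume
the following.
\begin{itemize}
\item[(A1)] Outside a compact set, $\Sigma$ is the exterior of a ball in
$\mathbb R^d$. There, $g$ differs from the Minkowski metric by terms whose
derivatives of order $k\le2$ are $O(|x|^{-\alpha-k})$, for some $\alpha>0$.
\item[(A2)] The circle acts freely away from the axis $\{\Phi=0\}$, and
$|\Phi|_h=O(|x|)$.
\item[(A3)] At each point, the span of $T$ and $\Phi$ contains a timelike vector.
\item[(A4)] The ergoregion is not empty.
\end{itemize}
Condition (A3) is automatic for the usual metrics of rotating stars, in which $\beta$
is a multiple of $\Phi$. By (A1), the surfaces of constant $t$ are Cauchy surfaces.
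Our goal is to find the asymptotic behavior of $\nu(m)$. We take $m\ne0$ and
$\|u\|_1^2=\int|\nabla u|^2N\dvol_h$. The constants $c,C>0$ will not depend on $m$.

The set where $T$ fails to be timelike is compact and, by (A3), disjoint from the
axis. Choose an invariant relatively compact neighborhood $\cO$ of it, with smooth
boundary, whose closure avoids the axis. Since timelike cones are convex, a partition
of unity and an average over the circle yield an invariant function
$\sigma\in C_c^\infty(\cO)$ such that $X=T+\sigma\Phi$ is timelike everywhere. Then
$|\beta+\sigma\Phi|_h\le(1-\delta)N$ for some $\delta>0$. From $\Phi u=imu$ and (A2)
we get
\begin{equation}\label{hardy}
 |m|\,\|(1+|x|)^{-1}u\|\le C\|u\|_1,\qquad\mbox{hence}\qquad\|Bu\|\le C\|u\|_1 ,
\end{equation}
where $|x|$ is extended to $\Sigma$ as a nonnegative continuous function. Writing
$Du=(\beta+\sigma\Phi)u-im\sigma u$, we also get
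\begin{equation}\label{garding}
 q(u,u)\ge c\|u\|_1^2-Cm^2\|\sigma u\|^2 .
\end{equation}
Together with the compactness theorem of Rellich, this proves (H1).

On functions of azimuthal number $m$, the operator $A$ agrees with
$A-C\sigma^2(\Phi^2+m^2)$, which is elliptic for large $C$. So solutions of
eq.~(\ref{pencil}) are smooth and have the unique continuation property (b). To prove
(H2), let $u\in\cF$ be a solution with real $\omega\ne0$. For large $|x|$, completing
the square brings the equation into the form
\[
 -(\partial_j-i\omega b_j)\,a^{jk}\,(\partial_k-i\omega b_k)\,u=\omega^2\rho\,u ,
\]
where $a^{jk}=\sqrt{|g|}\,g^{jk}$, $a^{jk}b_k=\sqrt{|g|}\,g^{0j}$ and
$\rho=a^{jk}b_jb_k-\sqrt{|g|}\,g^{00}$. The function $\rho^{1/2}u$ solves the same
equation with $a^{jk}/\rho$ in place of $a^{jk}$, with $1$ in place of $\rho$, and
with an additional real potential of size $O(|x|^{-2-\alpha})$. By (c), it vanishes
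for large $|x|$, and by (b), $u=0$. Thus Theorem~\ref{T1} applies.

Next we compute the Morse index. Let $A_m$ be the Dirichlet realization of $A$ on
functions of azimuthal number $m$ in $\cO$. On the $(d-1)$-dimensional quotient of
$\cO$ by the circle, $m^{-2}A_m$ is a magnetic Schr\"odinger operator with Planck
constant $1/|m|$. Its symbol is the function
\[
 p(x,\xi)=N^2|\xi|_h^2-(\beta\cdot\xi)^2
\]
on the reduced phase space $\{(x,\xi):\xi\cdot\Phi=\operatorname{sign}m\}/S^1$. Its
kinetic part is positive definite because $p>0$ on nonzero covectors with
$\xi\cdot\Phi=0$. By Weyl's law (d),
\begin{equation}\label{weyl}
 \#\{\mbox{eigenvalues of $A_m$ below $sm^2$}\}
 =\Big(\frac{|m|}{2\pi}\Big)^{d-1}\big(\mathcal V(s)+o(1)\big),
\end{equation}
where $\mathcal V(s)$ is the Liouville volume of $\{p<s\}$ over $\cO$. This volume is
continuous in $s$ and independent of the sign of $m$. The number
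$\mathcal V=\mathcal V(0)$ does not depend on $\cO$, and it is positive. Indeed, over
a point of the ergoregion there is a covector with $p<0$; it has $\xi\cdot\Phi\neq0$
and so can be normalized.

Clearly, $\kappa(m)$ is at least the number of negative eigenvalues of $A_m$. For an
upper bound, take smooth invariant real functions with $\chi_1^2+\chi_2^2=1$, where
$\chi_1\in C_c^\infty(\cO)$ equals $1$ near the support of $\sigma$. The usual
localization formula gives
\[
 q(u,u)\ge q(\chi_1u,\chi_1u)+q(\chi_2u,\chi_2u)-C\|1_\cO\,u\|^2 .
\]
By eqs~(\ref{hardy}) and (\ref{garding}), the second term is at least
$cm^2\|1_\cO\,\chi_2u\|^2$. For large $|m|$, this leaves
$q(u,u)\ge q(\chi_1u,\chi_1u)-C\|\chi_1u\|^2$, so $\kappa(m)$ is at most the number of
eigenvalues of $A_m$ below $C$. Hence
\begin{equation}\label{kappa}
 \kappa(m)=\Big(\frac{|m|}{2\pi}\Big)^{d-1}\big(\mathcal V+o(1)\big).
\end{equation}

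\subsection{Zero Frequency}

Nothing in our assumptions excludes stationary solutions, and Jordan chains built on
them could in principle absorb the whole Morse index. We must show that they do not.

\begin{lemma}\label{zero}
As $|m|\to\infty$, $\dim\cN_0=o(|m|^{d-1})$.
\end{lemma}

\begin{proof}
Let $n=\dim\cN_0$, and let $S$ be the restriction of $L$ to $\cN_0$. By ellipticity
and induction along Jordan chains, the elements of $\cN_0$ are smooth. So $e^{-itS}v$
represents a smooth solution $\psi$, polynomial in $t$. Let
$\mathcal T_{ab}=\Re(\partial_a\bar\psi\,\partial_b\psi)
-\frac12g_{ab}\,\partial^c\bar\psi\,\partial_c\psi$ be its energy-momentum tensor
and $e_0$ the future unit normal of $\Sigma$, and put
\begin{equation}\label{norm}
 \|v\|_X^2=2\int_\Sigma\mathcal T(e_0,X)\,\dvol_h
          =E(v,v)+2\int_\Sigma\sigma\,\mathcal T(e_0,\Phi)\,\dvol_h .
\end{equation}
As $X$ is uniformly timelike, this is a Hilbert norm equivalent to $\|u\|_1+\|w\|$,
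uniformly in $m$. The term $E(v,v)$ is constant in time. The compactly supported
current $\mathcal T(\cdot,\sigma\Phi)$ has divergence $\mathcal T(\nabla\sigma,\Phi)$,
so the time derivative of the other term is bounded by $C\|v\|_X^2$. Thus if we write
$S=S_1+iS_2$, with $S_1$ and $S_2$ self-adjoint for $\|\cdot\|_X$, then
$\|S_2\|\le C_0$, with $C_0$ independent of $m$.

Since $S$ is nilpotent, $\tr S^2=0$, and hence $\tr S_1^2=\tr S_2^2$. It follows that
\[
 \tr S^*S=2\tr S_2^2\le2C_0^2\,n .
\]
At most half of the eigenvalues of $S^*S$ can then exceed $4C_0^2$. So there is a
subspace $\mathcal W\subset\cN_0$ of dimension at least $n/2$ on which
$\|Lv\|_X\le2C_0\|v\|_X$.

Let $v=(u,w)\in\mathcal W$. Then $\|w\|_1+\|Au+2Bw\|\le C\|v\|_X$, and
eq.~(\ref{hardy}) gives $\|Au\|\le C\|v\|_X$. Moreover, $E(v,v)\le0$ and
eq.~(\ref{garding}) imply
\[
 \|v\|_X\le C|m|\,\|\chi_1u\| .
\]
So the map $v\mapsto\chi_1u$ is injective on $\mathcal W$. The commutator
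$[A,\chi_1]$ is a first order operator with compactly supported coefficients that do
not depend on $m$, and therefore
\[
 \|A_m(\chi_1u)\|\le C\big(\|Au\|+\|u\|_1\big)\le C|m|\,\|\chi_1u\| .
\]
By the spectral theorem, $\dim\mathcal W$ is at most the number of eigenvalues of
$A_m$ in $[-C|m|,C|m|]$. This is $o(|m|^{d-1})$, by eq.~(\ref{weyl}) and the
continuity of $\mathcal V(s)$.
\end{proof}

Theorem~\ref{T1}, eq.~(\ref{kappa}) and Lemma~\ref{zero} show that growing modes exist
for all large $|m|$. The causal Green function now transfers their growth to compactly
supported data. Let $\omega$ be the frequency of such a mode, and put
$\gamma=\Im\omega$. By Theorem~\ref{T1}, there is also a decaying mode
$\psi_-=e^{-i\bar\omega t}u_-$ with $u_-\in\cF$. Evaluating the left side of
eq.~(\ref{peierls}) at time $t$, we find for every test function $f$
\[
 \Big|\int_\cM\bar f\,\dot\psi_-\,\dvol_g\Big|=|E(Gf,\psi_-)|
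 \le C'e^{-\gamma t}\,\|(Gf)(t)\|_X ,
\]
where $C'$ depends only on $\psi_-$. If the integral is nonzero, then
$\|(Gf)(t)\|_X$ grows at least like $e^{\gamma t}$. Since $E(Gf,Gf)$ is constant,
eq.~(\ref{norm}) shows that this growth takes place in $\cO$. Every solution with
smooth compactly supported data is of the form $Gf$, so we have proved our main
result.

\begin{theorem}\label{T2}
Under (A1)--(A4), the wave equation has smooth, finite energy, exponentially growing
modes for every sufficiently large $|m|$. Their number satisfies
\[
 \nu(m)=\Big(\frac{|m|}{2\pi}\Big)^{d-1}\big(\mathcal V+o(1)\big),
\]
where $\mathcal V>0$ is the Liouville volume of
$\{\xi\cdot\Phi=1,\ N|\xi|_h<|\beta\cdot\xi|\}/S^1$. Moreover, there is $\gamma>0$
such that for all smooth compactly supported Cauchy data outside a closed hyperplane,
the solution satisfies
\[
 \liminf_{t\to\infty}\;e^{-2\gamma t}\int_\cO\big(|\dot\psi|^2+|\nabla\psi|^2\big)
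 \,\dvol_h>0 .
\]
\end{theorem}

If $\beta=-\sigma_0\Phi$ with $\sigma_0\ge0$, so that frames are dragged in one
direction only, the count is exact. In that case $B=m\sigma_0$, and unique
continuation shows that $\langle u,Bu\rangle\ne0$ for stationary $u\neq0$. Hence
$\nu(m)=\kappa(m)$ for every $m\ne0$.

\subsection{Kerr-AdS Space-Time}

Let $M>0$ and $0<|a|<\ell$, and put
\[
 \Delta=(r^2+a^2)\Big(1+\frac{r^2}{\ell^2}\Big)-2Mr,\quad
 \Delta_\theta=1-\frac{a^2}{\ell^2}\cos^2\theta,\quad
 \varrho^2=r^2+a^2\cos^2\theta .
\]
We assume that $\Delta$ has a largest positive root $r_+$, which is simple, and take
$\Sigma=(r_+,\infty)\times S^2$. Write $\varrho_+$ for the value of $\varrho$ at $r_+$,
and set $\varpi=(1-a^2/\ell^2)/(r_+^2+a^2)$ and $\Omega_H=a\varpi$. We use
Boyer-Lindquist coordinates, with the angle $\varphi$ corotating with the horizon, so
that $T$ is the horizon Killing field. The inverse metric is then
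\[
 \varrho^2g^{-1}=
 -\frac{\big((r^2+a^2)\partial_t-\Omega_H(r^2-r_+^2)\partial_\varphi\big)^2}{\Delta}
 +\frac{\big(a\sin^2\!\theta\,\partial_t+\varpi\varrho_+^2\partial_\varphi\big)^2}
       {\Delta_\theta\sin^2\theta}
 +\Delta\,\partial_r^2+\Delta_\theta\,\partial_\theta^2 ,
\]
and the volume element is a constant times $\varrho^2dt\,dr\,dS$, with $dS$ the area
element of $S^2$. Dropping this constant, we read off that
$\|u\|^2=\int W|u|^2dr\,dS$, $B=-mY/W$ and
\[
 q(u,u)=\int\Big(\Delta|\partial_ru|^2+\Delta_\theta|\partial_\theta u|^2
        +(\mu^2\varrho^2+m^2\varpi^2F)|u|^2\Big)\,dr\,dS ,
\]
where
\begin{gather*}
 W=\frac{(r^2+a^2)^2}{\Delta}-\frac{a^2\sin^2\theta}{\Delta_\theta},\qquad
 Y=\Omega_H\Big(\frac{(r^2+a^2)(r^2-r_+^2)}{\Delta}
                +\frac{\varrho_+^2}{\Delta_\theta}\Big),\\
 F=\frac{\varrho_+^4}{\Delta_\theta\sin^2\theta}-\frac{a^2(r^2-r_+^2)^2}{\Delta}.
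\end{gather*}
Here $W\ge r^2(1-a^2/\ell^2)/(1+r^2/\ell^2)$ is bounded away from zero, while $Y$ and
the second term of $F$ are bounded. Most importantly, $Y$ has a fixed sign.

Suppose that $\mu^2\ell^2>-9/4$, which is the Breitenlohner-Freedman bound. Fix
$m\neq0$ and take
\[
 \|u\|_1^2=\int\big(\Delta|\partial_ru|^2+|\nabla_{S^2}u|^2+r^2|u|^2\big)\,dr\,dS .
\]
Hardy's inequality $\int r^4|u'|^2dr\ge\frac94\int r^2|u|^2dr$, applied with a cutoff
to large $r$, gives $q(u,u)+C\int|u|^2dr\,dS\ge c\|u\|_1^2$, with constants that may
now depend on $m$. The embedding of $\cE$ into $L^2(dr\,dS)$ is compact. At infinity,
this is due to the weight $r^2$. Near the horizon, $\|\cdot\|_1$ is equivalent to the
$H^1$ norm on the product of $S^2$ with a disc of radial coordinate $\sqrt{r-r_+}$.
Thus (H1) holds, with $\chi$ a multiple of $W^{-1/2}$.

Eq.~(\ref{pencil}) separates. Its angular part is the operator
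\[
 S_\omega=-\frac1{\sin\theta}\,\partial_\theta\,\Delta_\theta\sin\theta\,\partial_\theta
 +\mu^2a^2\cos^2\theta
 +\frac{(a\omega\sin^2\theta-m\varpi\varrho_+^2)^2}{\Delta_\theta\sin^2\theta},
\]
a bounded perturbation of the self-adjoint Sturm-Liouville operator $S_0$. For an
eigenvalue $\lambda$ of $S_\omega$, the radial equation is
\begin{equation}\label{radial}
 (\Delta R')'+\Big(\frac{K^2}{\Delta}-\mu^2r^2-\lambda\Big)R=0,\qquad
 K=(r^2+a^2)\,\omega+m\Omega_H(r^2-r_+^2).
\end{equation}
Let $u\in\cF$ be a nonzero solution of eq.~(\ref{pencil}); it is smooth, by
ellipticity as before. By Keldysh's theorem (e), there is a root vector $e$ of
$S_\omega^*$ for which $R(r)=\int\bar e\,u(r,\cdot)\,dS$ does not vanish identically.
If we choose $e$ of least rank with this property, then $R$ solves eq.~(\ref{radial}),
and $\int(r^2+\Delta^{-1})|R|^2dr<\infty$.

The point $r_+$ is a regular singular point, with exponents $\pm i\omega k_+$, where
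$k_+=(r_+^2+a^2)/\Delta'(r_+)$. For real $\omega\ne0$, no nonzero solution satisfies
the integrability condition, which proves (H2). For $\Im\omega>0$, the condition forces
$R$ to be $(r-r_+)^{-i\omega k_+}$ times an analytic function, so that
$e^{-i\omega t}R$ is smooth across the future horizon. At infinity, it selects the
Dirichlet behavior $R\sim r^{-3/2-\sqrt{9/4+\mu^2\ell^2}}$. Multiplying $R$ by an
eigenfunction of $S_\omega$ therefore yields a separated mode with these properties.

As $B$ has a fixed sign, Theorem~\ref{T1} gives $\nu(m)=\kappa(m)$. On the equator,
$F\to r_+^4-a^2\ell^2$ as $r\to\infty$. If this limit is negative, then $F<0$ on an open
set, and $q$ is negative definite on any given finite-dimensional space of profiles
supported there as soon as $|m|$ is large. We arrive at the following conclusion.

\begin{theorem}\label{T3}
On a non-extremal rotating Kerr-AdS space-time, for $\mu^2\ell^2>-9/4$ and Dirichlet
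boundary conditions, $\nu(m)=\kappa(m)$ for every $m\ne0$. If the Hawking-Reall bound is
violated, that is, if $r_+^2<|a|\ell$, then $\nu(m)\to\infty$ as $|m|\to\infty$. In
particular, for every such mass and all large $|m|$, there is an exponentially growing
separated mode which is smooth across the future horizon.
\end{theorem}

\subsection{Kerr Space-Time}

Now let $\ell=\infty$, $0<a<M$ and $\mu>0$; negative $a$ is covered by a reflection.
Fix $m$ with $m\Omega_H>\mu$. The Morse index is then infinite, so we shall work
directly with the symplectic flux.

We return to the nonrotating angle, which shifts $\omega$ by $m\Omega_H$ and gives
$K=(r^2+a^2)\omega-am$ in eq.~(\ref{radial}). At $\omega=\mu$, the angular eigenvalues
are real and simple and tend to infinity. Each extends to a holomorphic function
$\lambda(\omega)$ near $\mu$, real for real $\omega$. Let $R_H$ be the solution that
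behaves like $(r-r_+)^{-iK(r_+)/\Delta'(r_+)}$ at $r_+$. It is holomorphic in $\omega$
near $\mu$ and gives a mode that is smooth across the future horizon. At $\omega=\mu$,
its radial symplectic flux is the constant
\[
 J=\Im(\Delta\bar R_HR_H')=-K(r_+)=(r_+^2+a^2)(m\Omega_H-\mu)>0 .
\]
We shall use two normal forms of eq.~(\ref{radial}). The function $y=\Delta^{1/2}R$
solves $y''+Qy=0$, where
\[
 Q=\frac{K^2+M^2-a^2}{\Delta^2}-\frac{\mu^2r^2+\lambda}{\Delta}
  =\omega^2-\mu^2+\frac Zr+O(r^{-2}),\qquad Z=2M(2\omega^2-\mu^2).
\]
In the variable $s=\sqrt r$, the function $z=r^{-1/4}y$ solves $z_{ss}+Pz=0$, where
\[
 P=4s^2Q-\frac3{4s^2}=4Z+4(\omega^2-\mu^2)s^2+O(s^{-2}).
\]
At $\omega=\mu$, we have $P=k^2+O(s^{-2})$ with $k=\sqrt{8M}\,\mu$. We call a solution
\emph{outgoing} if $z$ is asymptotic to a nonzero multiple of $e^{iks}$.

\begin{lemma}\label{threshold}
If $\lambda=\lambda(\mu)$ is large enough, then $R_H$ is not outgoing at $\omega=\mu$.
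\end{lemma}

\begin{proof}
The constants $c,C$ will not depend on $\lambda$. In the variable $\tau$ with
$d\tau=dr/\Delta$, the function $R=R_H$ solves $R_{\tau\tau}=UR$, where
$U=\Delta(\mu^2r^2+\lambda)-K^2$. Put $r_1=r_++2$. For large $\lambda$, $U$ is increasing
on $(r_+,r_1]$, starting from $-J^2$. So $|R_\tau|^2-U|R|^2$ is decreasing there,
starting from $2J^2$. Since $J\le|R||R_\tau|$, we get
\[
 J^2\le2J^2|R|^2+U|R|^4,\qquad\mbox{hence}\qquad|R|\ge c\lambda^{-1/4}
 \quad\mbox{on }(r_+,r_1].
\]
At the zero of $U$ in this interval, $|R_\tau|\le\sqrt2\,J$. Beyond it,
$|R|_{\tau\tau}\ge U|R|\geq0$, and $U\ge c\lambda$ on $[r_1-1,r_1]$. Therefore
$|R|_\tau\ge c\lambda^{3/4}$ at $r_1$. The factor $z/R=\Delta^{1/2}r^{-1/4}$ is
increasing, so also $|z|_s\ge c\lambda^{3/4}$ at $r_1$.

On $[r_1,\infty)$, $P$ is the sum of $-4\lambda r/\Delta$, whose $r$-derivative is at
least $c\lambda r^{-2}$, and a function independent of $\lambda$, whose $r$-derivative
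is $O(r^{-2})$. For large $\lambda$, $P$ thus increases from a negative value to $k^2$.
Up to its zero $s_*$, $|z|$ is convex, so $|z_s(s_*)|\ge c\lambda^{3/4}$. On the other
hand, $|z_s|^2+P|z|^2$ is increasing. If $z$ is outgoing, its limit is
$2k\Im(\bar zz_s)=4kJ$. Then $|z_s(s_*)|^2\le4kJ$, which is impossible for large
$\lambda$.
\end{proof}

Fix such a branch $\lambda(\omega)$. Since $\partial_\omega Q=2\omega+O(1/r)$, we can
choose a radius $r_0$ and a small disc $\mathcal U$ centered at $\mu$ such that
$\Im Q\ge\mu\Im\omega$ whenever $r\ge r_0$, $\omega\in\mathcal U$ and $\Im\omega>0$.
For $\omega\in\mathcal U\setminus[\mu,\infty)$, let $y_\infty$ be the solution that
decays exponentially as $r\to\infty$. Let $\zeta_\infty(\omega)$ and $\zeta_H(\omega)$
be the logarithmic derivatives of $y_\infty$ and of $\Delta^{1/2}R_H$ at $r_0$. The
function $\zeta_\infty$ is meromorphic, and real for real $\omega<\mu$. For
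$\Im\omega>0$, it is holomorphic with $\Im\zeta_\infty>0$, because
\[
 \Im(\bar y_\infty y_\infty')(r_0)=\int_{r_0}^\infty\Im Q\,|y_\infty|^2dr>0 .
\]
Since $J>0$, we may shrink $\mathcal U$ so that $\zeta_H$ is bounded and holomorphic,
with $\Im\zeta_H\ge c>0$. This is where superradiance enters. Define
\[
 \Theta(\omega)=\frac{\zeta_\infty(\omega)-\zeta_H(\omega)}
                     {\zeta_\infty(\omega)-\overline{\zeta_H(\bar\omega)}} .
\]
This function is bounded and holomorphic in the upper half of $\mathcal U$, where its
zeros are frequencies of growing modes. It satisfies
$\Theta(\bar\omega)=1/\overline{\Theta(\omega)}$, and it equals $1$ at the poles of
$\zeta_\infty$. We need two further facts about it.

First, $\Theta$ has a limit $\Theta_*\notin\{0,1\}$ along the ray $\omega=\mu+x(-2+i)$
as $x\downarrow0$. To see this, put $f=4Z+4(\omega^2-\mu^2)s^2$. On the ray,
$\Im f>0$ and $|f|$ is comparable to $1+xs^2$. The error integral of the
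Liouville-Green approximation (f) over $[s_0,\infty)$ is then $O(1/s_0+\sqrt x)$, and the
solution it provides is the decaying one. Hence any limit, as $x\downarrow0$, of
decaying solutions with normalized data at $r_0$ satisfies $z_s/z=ik+O(1/s)$ and is
outgoing. So $\zeta_\infty$ tends to the logarithmic derivative of the outgoing
solution. This is finite and has positive imaginary part, since the outgoing flux is
positive, and it differs from $\zeta_H(\mu)$ by Lemma~\ref{threshold}.

Second, for a fixed small $x_0$, the number of poles of $\zeta_\infty$ in
$[\mu-x_0,\mu-x]$ is at least $cx^{-1/2}$ as $x\downarrow0$. Indeed, at $\omega=\mu-x$
we have $Q\ge x$ on $[\epsilon/x,2\epsilon/x]$, for a fixed small $\epsilon$. By Sturm
comparison, $y_\infty$ then has at least $cx^{-1/2}$ zeros in $(r_0,\infty)$. As
$\omega$ varies, the number of these zeros changes only when one of them crosses $r_0$,
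that is, at a pole of $\zeta_\infty$, and then by at most one.

Suppose now that $\Theta$ has no zeros in the upper half of some neighborhood of $\mu$.
For small $x$, the functions $\Theta_x(\xi)=\Theta(\mu+x\xi)$ are then holomorphic and
without zeros near the closed disc $|\xi+2|\le3/2$. The harmonic functions
$H_x=\log|\Theta_x|$ are odd under conjugation and uniformly bounded above on the upper
semicircle $\Gamma$. Poisson's formula for odd functions reads
\[
 H_x(\xi)=\Im\xi\int_\Gamma\Pi(\xi,\eta)\,\Im\eta\;H_x(\eta)\,|d\eta| ,
\]
with a kernel $\Pi$ that lies between positive constants when $\xi$ stays in a compact
subset of the open disc. By the first fact, $H_x(-2+i)$ is bounded. Together with the
upper bound, this shows that $\int_\Gamma\Im\eta\,|H_x(\eta)|\,|d\eta|$ is bounded, so
the $\Theta_x$ form a normal family in the open disc. None of its limits as
$x\downarrow0$ is the constant $1$, since $\Theta_*\neq1$. By Hurwitz's theorem, the
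number of solutions of $\Theta_x=1$ in $[-3,-1]$ is therefore bounded. But then
$\zeta_\infty$ has only $O(\log(1/x))$ poles in $[\mu-x_0,\mu-x]$, contrary to the
second fact. This proves our last theorem.

\begin{theorem}\label{T4}
On every Kerr space-time with $0<|a|<M$, for every mass $\mu>0$ and every $m$ with
$m\Omega_H>\mu$, the Klein-Gordon equation has infinitely many exponentially growing
modes of azimuthal number $m$. They are smooth across the future horizon and decay
exponentially at spatial infinity, and their frequencies accumulate at $\mu$.
\end{theorem}

\section{Conclusions and Outlook}

The use of canonical energy as a test of stability goes back to Friedman \cite{Fr} and
to Hollands and Wald \cite{HW}. Counting eigenvalues by a Morse index is also an old
idea. Theorem~\ref{T1} is a version of it adapted to our spaces, close to the index
formulas of \cite{KKS,LZ} and to the treatment of the Klein-Gordon equation in
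\cite{LNT}, and we claim no originality for the principle. The trace identity in
Lemma~\ref{zero} is familiar from the theory of Volterra operators. The modes of
Theorems~\ref{T2} and~\ref{T4} were predicted by the formal computations of \cite{CS}
and \cite{ZE,De}, respectively.

What is new, as far as we know, is (a) the bound on the Jordan chains at frequency zero,
which replaces the unbounded growth of \cite{Mo2} by exponential growth for all metrics
satisfying (A1)--(A4), with no genericity assumption, (b) the count of the growing
modes, and (c) the removal of the restrictions on the mass in \cite{SR,Do}.

Our results concern scalar fields, and Theorem~\ref{T2} requires axial symmetry. Without
it, the Morse index is infinite, and we do not know whether the instability established
in \cite{Mo2} is always exponential. Nor have we treated extremal black holes. For
electromagnetic and gravitational perturbations, the symplectic form and the canonical
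energy are available in the same way, but an analogue of Theorem~\ref{T1} would first
require dealing with the gauge freedom.

\section*{Appendix: Tools from Spectral Theory}

\noindent(a) \emph{Pontryagin's theorem} \cite{Po,Bo}. A self-adjoint operator in a
Pontryagin space with $\kappa$ negative squares has a $\kappa$-dimensional invariant
subspace, contained in its domain, on which the scalar product is nonpositive and all
eigenvalues have nonnegative imaginary part. Its nonreal spectrum consists of finitely
many eigenvalues and is symmetric about the real axis.

\medskip\noindent(b) \emph{Unique continuation} \cite{Ar}. On a connected manifold, a
solution of a scalar second order elliptic equation, with smooth coefficients and real
principal part, vanishes identically if it vanishes on a nonempty open set.

\medskip\noindent(c) \emph{Absence of positive eigenvalues} \cite{IU}. Let
$a^{jk}=a^{kj}$, $b_j$ and $V$ be smooth real functions outside a ball in
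$\mathbb R^d$. Suppose that $a^{jk}\to\delta^{jk}$ at infinity and that $\partial a$,
$\partial^2a$, $\partial b$ and $V$ are $o(1/|x|)$. If $\lambda>0$,
\[
 -(\partial_j-ib_j)\,a^{jk}\,(\partial_k-ib_k)\,u+Vu=\lambda u ,
\]
and $u$ and $(\partial-ib)u$ are square integrable, then $u=0$ for large $|x|$.

\medskip\noindent(d) \emph{Weyl's law} \cite{DS,RS}. Consider a magnetic Schr\"odinger
operator with smooth coefficients, Planck constant $\hbar$ and symbol $p$ on a compact
$n$-dimensional manifold with boundary. The number of its Dirichlet eigenvalues below
$s$ is $(2\pi\hbar)^{-n}(\mathrm{vol}\{p<s\}+o(1))$ as $\hbar\to0$. By Dirichlet-Neumann
bracketing this statement is local, so it also holds on the powers of a line bundle.

\medskip\noindent(e) \emph{Keldysh's theorem} \cite{GK}. If a self-adjoint operator has
its resolvent in a Schatten class, then every bounded perturbation of it has compact
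resolvent and a complete system of root vectors.

\medskip\noindent(f) \emph{Liouville-Green approximation} \cite[Ch.~6]{Ol}. Let $f$ and
$f_1$ be holomorphic near $[s_0,\infty)$, with $\Im f>0$ on this half-line, and suppose
that
\[
 I=\int_{s_0}^\infty\big(|f_1||f|^{-1/2}+|f''||f|^{-3/2}+|f'|^2|f|^{-5/2}\big)\,ds\le1 .
\]
Then $z''+(f+f_1)z=0$ has a solution $z=f^{-1/4}\exp(i\int\sqrt f\,ds)\,(1+\varepsilon)$,
where the principal root is taken, and $|\varepsilon|+|f|^{-1/2}|\varepsilon'|\le CI$
with an absolute constant $C$.

\begin{thebibliography}{99}
\small

\bibitem{Fr} J.L. Friedman, Ergosphere instability,
Commun. Math. Phys. \textbf{63} (1978) 243--255.

\bibitem{CS} N. Comins and B.F. Schutz, On the ergoregion instability,
Proc. R. Soc. Lond. A \textbf{364} (1978) 211--226.

\bibitem{ZE} T.J.M. Zouros and D.M. Eardley, Instabilities of massive scalar
perturbations of a rotating black hole, Ann. Phys. \textbf{118} (1979) 139--155.

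\bibitem{De} S. Detweiler, Klein-Gordon equation and rotating black holes,
Phys. Rev. D \textbf{22} (1980) 2323--2326.

\bibitem{HR} S.W. Hawking and H.S. Reall, Charged and rotating AdS black holes and
their CFT duals, Phys. Rev. D \textbf{61} (2000) 024014.

\bibitem{SR} Y. Shlapentokh-Rothman, Exponentially growing finite energy solutions for
the Klein-Gordon equation on sub-extremal Kerr spacetimes,
Commun. Math. Phys. \textbf{329} (2014) 859--891.

\bibitem{Do} D. Dold, Unstable mode solutions to the Klein-Gordon equation in
Kerr-anti-de Sitter spacetimes, Commun. Math. Phys. \textbf{350} (2017) 639--697.

\bibitem{Mo1} G. Moschidis, Superradiant instabilities for short-range non-negative
potentials on Kerr spacetimes and applications,
J. Funct. Anal. \textbf{273} (2017) 2719--2813.

\bibitem{HW} S. Hollands and R.M. Wald, Stability of black holes and black branes,
Commun. Math. Phys. \textbf{321} (2013) 629--680.

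\bibitem{GHIW} S.R. Green, S. Hollands, A. Ishibashi and R.M. Wald, Superradiant
instabilities of asymptotically anti-de Sitter black holes,
Class. Quantum Grav. \textbf{33} (2016) 125022.

\bibitem{Mo2} G. Moschidis, A proof of Friedman's ergosphere instability for scalar
waves, Commun. Math. Phys. \textbf{358} (2018) 437--520.

\bibitem{PW} K. Prabhu and R.M. Wald, Black hole instabilities and exponential growth,
Commun. Math. Phys. \textbf{340} (2015) 253--290.

\bibitem{FR} M. Forger and S.V. Romero, Covariant Poisson brackets in geometric field
theory, Commun. Math. Phys. \textbf{256} (2005) 375--410.

\bibitem{CW} \v C. Crnkovi\'c and E. Witten, Covariant description of canonical
formalism in geometrical theories, in: \emph{Three Hundred Years of Gravitation},
Cambridge University Press, 1987.

\bibitem{KKS} T. Kapitula, P.G. Kevrekidis and B. Sandstede, Counting eigenvalues via
the Krein signature in infinite-dimensional Hamiltonian systems,
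Physica D \textbf{195} (2004) 263--282.

\bibitem{LZ} Z. Lin and C. Zeng, Instability, index theorem, and exponential trichotomy
for linear Hamiltonian PDEs, Mem. Amer. Math. Soc. \textbf{275} (2022).

\bibitem{LNT} H. Langer, B. Najman and C. Tretter, Spectral theory of the Klein-Gordon
equation in Pontryagin spaces, Commun. Math. Phys. \textbf{267} (2006) 159--180.

\bibitem{Po} L.S. Pontryagin, Hermitian operators in spaces with indefinite metric,
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{8} (1944) 243--280.

\bibitem{Bo} J. Bogn\'ar, \emph{Indefinite Inner Product Spaces}, Springer, 1974.

\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic
partial differential equations or inequalities of second order,
J. Math. Pures Appl. \textbf{36} (1957) 235--249.

\bibitem{IU} T. Ikebe and J. Uchiyama, On the asymptotic behavior of eigenfunctions of
second-order elliptic operators, J. Math. Kyoto Univ. \textbf{11} (1971) 425--448.

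\bibitem{DS} M. Dimassi and J. Sj\"ostrand, \emph{Spectral Asymptotics in the
Semi-Classical Limit}, Cambridge University Press, 1999.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV},
Academic Press, 1978.

\bibitem{GK} I.C. Gohberg and M.G. Krein, \emph{Introduction to the Theory of Linear
Nonselfadjoint Operators}, American Mathematical Society, 1969.

\bibitem{Ol} F.W.J. Olver, \emph{Asymptotics and Special Functions},
Academic Press, 1974.

\end{thebibliography}

\end{document}
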